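\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
\newcommand{\W}{\mathcal W}
\newcommand{\wh}{\widehat}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Noncommutative maximal singular integrals]
{A short proof of the weak type $(1,1)$ criterion for noncommutative maximal singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46L52; Secondary 42B20}
\keywords{Noncommutative Calder\'on-Zygmund decomposition, maximal inequalities, H\"ormander condition, weak $(1,1)$}

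\begin{abstract}
We give a short, self-contained proof of the criterion of Hong, Lai and Xu for the weak type $(1,1)$ of maximal Calder\'on-Zygmund operators acting on operator-valued functions. The bad function is not split into diagonal and off-diagonal parts, the truncations are not smoothed, and no maximal theorem is invoked. The proof rests on one estimate for the integral of the bad function against a scalar function, which it suffices to check on characteristic functions.

The argument needs only the H\"ormander condition in place of the original $L_2$-integral regularity condition. As a byproduct, it answers Parcet's question on the sufficiency of the H\"ormander condition for kernels that need not be of convolution type.
\end{abstract}

\maketitle

\section{Introduction and main results}

The endpoint theory of singular integrals on operator-valued functions began with Parcet \cite{P}. He built a Calder\'on-Zygmund decomposition from Cuculescu's projections \cite{Cuc} and proved the weak type $(1,1)$ inequality for Lipschitz kernels. Cadilhac \cite{C} shortened the proof. Later Cadilhac, Conde-Alonso and Parcet \cite{CCP} found a better decomposition, which works under an $L_2$ form of the H\"ormander condition.

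Maximal inequalities raise a further difficulty, because a family of operators has no pointwise supremum. They are formulated through a common projection, or through the vector-valued spaces of Pisier \cite{Pi} and Junge \cite{J}. For truncated singular integrals, the basic result is the criterion of Hong, Lai and Xu \cite[Theorem 1.1]{HLX}. The purpose of this paper is to give a simpler proof of it.

\medskip

Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$, and equip $\N=L_\infty(\R^d)\overline\otimes\M$ with the trace $\varphi=\int\otimes\,\tau$. Let $k$ be a measurable complex-valued kernel, defined off the diagonal of $\R^d\times\R^d$. We consider the size condition
\begin{equation}\label{size}
|k(x,y)|\le \frac{C}{|x-y|^{d}}
\end{equation}
and the H\"ormander condition
\begin{equation}\label{hor}
\sup_{y\ne z}\int_{|x-y|\ge2|y-z|}|k(x,y)-k(x,z)|\,dx<\infty .
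\end{equation}
Under \eqref{size}, the truncated integrals
$$T_\varepsilon f(x)=\int_{|x-y|>\varepsilon}k(x,y)f(y)\,dy,\qquad \varepsilon>0,$$
converge absolutely for $f\in L_p(\N)$, $1\le p<\infty$.

\begin{thm}\label{main}
Let $k$ satisfy \eqref{size} and \eqref{hor}. Suppose that, for some $1<p_0<\infty$,
\begin{equation}\label{strong}
\|(T_\varepsilon f)_{\varepsilon>0}\|_{L_{p_0}(\N;\ell_\infty)}\le C\|f\|_{p_0},\qquad f\in L_{p_0}(\N).
\end{equation}
Then for every $f\in L_1(\N)$ and $\lambda>0$ there is a projection $e\in\N$ with
\begin{equation}\label{weak}
\sup_{\varepsilon>0}\|e(T_\varepsilon f)e\|_\infty\le\lambda
\quad\text{and}\quad
\varphi(e^\perp)\lesssim\frac{\|f\|_1}{\lambda}.
\end{equation}
\end{thm}

In \cite{HLX} this is proved with \eqref{hor} replaced by $\sum_{m\ge1}\delta_2(m)<\infty$, where
$$\delta_q(m)=\sup_{\substack{R>0,\ y\in\R^d\\|v|\le R}}
\Big((2^mR)^{d(q-1)}\int_{2^mR\le|x-y|\le2^{m+1}R}|k(x,y+v)-k(x,y)|^q\,dx\Big)^{1/q}.$$
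Taking $v=z-y$ and $R=|v|$, we see that the integral in \eqref{hor} is at most $\sum_m\delta_1(m)\le C_d\sum_m\delta_2(m)$. Hence Theorem \ref{main} contains their criterion.

The same proof applies to the operator itself and contains \cite[Theorem 1.2]{HLX}.

\begin{thm}\label{single}
Let $k$ be locally integrable off the diagonal and satisfy \eqref{hor}. Let $T$ be a linear operator on scalar functions such that $Tu(x)=\int k(x,y)u(y)\,dy$ for almost every $x\notin\operatorname{supp}u$, whenever $u$ is bounded and compactly supported. If $T\otimes id_\M$ is bounded on $L_{p_0}(\N)$ for some $1<p_0<\infty$, then it extends from step functions to a bounded map $L_1(\N)\to L_{1,\infty}(\N)$.
\end{thm}

Parcet asked in \cite[Remark 5.5]{P} whether \eqref{hor} suffices. Lai and L. Xu \cite{LX} proved the maximal criterion under an $L_1$-type condition with a supremum inside the integral, leaving open the case $\sum_m\delta_1(m)<\infty$. Recently Hong, L. Wang, X. Wang and B. Xu \cite{HWWX1} obtained both conclusions above for convolution operators, and they point out that their method does not reach general kernels. To our knowledge, Theorems \ref{main} and \ref{single} are new for such kernels.

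\medskip

We now explain the proof. The argument of \cite{HLX} first passes to real kernels and then, by Mei's Hardy-Littlewood maximal theorem \cite{M}, to smooth lacunary truncations. It estimates the smoothed kernels on annuli and treats the diagonal and off-diagonal bad functions separately. The off-diagonal one gives four terms, which are handled through column spaces and $L_{1/2}$ quasi-norms. None of these steps is needed here.

We keep the decomposition $f=g+b$ of \cite{CCP}, but leave $b$ whole. In the commutative case, the integral of $b$ against a scalar function $h$ is bounded by a sum of weighted oscillations of $h$ over the bad cubes. Proposition \ref{key} says that this remains true for operator-valued $f$. By the layer-cake formula one may take for $h$ the characteristic function of a set $S$, and since $b$ has mean zero one may replace $S$ by its complement. The estimate then follows by stopping at the cubes that are more than half filled by $S$. We apply it to $h=k(x,\cdot)$ on the Whitney cubes of $\R^d\setminus\{x\}$ and integrate in $x$. Only boundedly many of these cubes cross the sphere $|x-y|=\varepsilon$, and each of them contributes $O(\lambda)$. The sources of the individual ingredients are given in Remarks \ref{credit1} and \ref{credit2}.

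Section 2 recalls the decomposition, with proofs. Section 3 contains the oscillation estimate and Section 4 completes the proof of Theorem \ref{main}. Theorem \ref{single} is proved in Section 5.

\textbf{Notation:} $X\lesssim Y$ means $X\le CY$, where $C$ depends only on $d$, $p_0$ and the constants in the hypotheses.

\section{Preliminaries}

\subsection{Noncommutative $L_p$-spaces}
We refer to \cite{FK} for the spaces $L_p$ and $L_{1,\infty}$, and identify $L_p(\N)$ with $L_p(\R^d;L_p(\M))$ for $p<\infty$. We use H\"older's inequality and the bound $\varphi(\bigvee e_j)\le\sum\varphi(e_j)$ for projections. We also use Chebyshev's inequality: if $a\in L_p(\N)$ is positive and $e=\chi_{[0,\lambda]}(a)$, then $eae\le\lambda$ and $\varphi(e^\perp)\le\lambda^{-p}\|a\|_p^p$.

The norm of a family $(x_\varepsilon)$ in $L_p(\N;\ell_\infty)$ is the infimum of $\|a\|_{2p}\|c\|_{2p}$ over all factorizations $x_\varepsilon=ay_\varepsilon c$ with $\sup_\varepsilon\|y_\varepsilon\|_\infty\le1$.

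\subsection{Step functions}
Let $\Q_n$ be the set of half-open dyadic cubes of side $2^{-n}$, called cubes of generation $n$. The letters $P,Q,R$ always denote dyadic cubes. We write $\ell(Q)$ for the side of $Q$, $\wh Q$ for its parent, and $f_Q$ for the mean of $f$ on $Q$. A \emph{step function} is a finite sum $\sum a_Q\chi_Q$, where each $a_Q\in\M$ has support of finite trace.

It suffices to prove \eqref{weak} for positive step functions. Indeed, step functions are dense in $L_1(\N)$ and each is a combination of four positive ones. So any $f\in L_1(\N)$ can be written as $\sum_{j\ge1}c_jf_j$, with $|c_j|=1$ and positive step functions $f_j$ satisfying $\|f_j\|_1\lesssim4^{-j}\|f\|_1$. Let $e_j$ be the projection given by \eqref{weak} for $f_j$ at height $2^{-j}\lambda$. By \eqref{size}, $T_\varepsilon f(x)=\sum_jc_jT_\varepsilon f_j(x)$ in $L_1(\M)$, uniformly in $x$. Hence $e=\bigwedge_je_j$ satisfies \eqref{weak} for $f$.

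\subsection{Noncommutative Calder\'on-Zygmund decomposition}
From now on, fix $\lambda>0$ and a positive step function $f$, constant on the cubes of $\Q_L$. We have $f_Q\le\lambda$ for all cubes of sufficiently large side, and for these we put $q_Q=1$ and $p_Q=0$. Cuculescu's projections for the smaller cubes are defined recursively by
$$p_Q=\chi_{(\lambda,\infty)}(q_{\wh Q}f_Qq_{\wh Q}),\qquad q_Q=q_{\wh Q}-p_Q .$$
Thus $q_Qf_Qq_Q\le\lambda$ and $p_Qf_Qp_Q\ge\lambda p_Q$. Since $f_Q\le2^df_{\wh Q}$, we also have
\begin{equation}\label{cuc}
p_Qf_Qp_Q+q_Qf_Qq_Q=q_{\wh Q}f_Qq_{\wh Q}\le2^d\lambda .
\end{equation}
Only finitely many $p_Q$ are nonzero, and none of generation greater than $L$. The projections $p_Q\chi_Q\in\N$ are pairwise orthogonal. Put $q=1-\sum_Qp_Q\chi_Q$, which equals $q_Q$ on every cube $Q$ of generation at least $L$. Define
$$g=qfq+\sum_Qp_Qf_Qp_Q\chi_Q,\qquad b=f-g,\qquad b^Q=q_{\wh Q}\,b\,q_{\wh Q}\,\chi_Q .$$
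In the commutative case, $b^Q$ is the sum of all the classical bad pieces whose cubes lie in $Q$.

\begin{lem}\label{cz}
The following assertions hold.
\begin{itemize}
\item[(i)] $\lambda\sum_Q|Q|\tau(p_Q)\le\sum_Q\int_Q\tau(p_Qf)\le\|f\|_1$.
\item[(ii)] $0\le g\le2^d\lambda$ and $\|g\|_1=\|f\|_1$.
\item[(iii)] $\int b^Q=0$ for every $Q$, and $b^Q=0$ if $Q$ has generation greater than $L$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Use $\lambda p_Q\le p_Qf_Qp_Q$ and note that the middle sum is $\varphi(q^\perp f)$.

(ii) The summands of $g$ have orthogonal supports and lie between $0$ and $2^d\lambda$ by \eqref{cuc}. Moreover $\varphi(g)=\varphi(qf)+\varphi(q^\perp f)$.

(iii) The second claim holds because $qbq=0$. On any cube $Q$ we have $q_{\wh Q}gq_{\wh Q}-q_Qgq_Q=p_Qf_Qp_Q$, which by \eqref{cuc} is the mean of $q_{\wh Q}fq_{\wh Q}-q_Qfq_Q$ on $Q$. Hence $\int b^Q=\int_Qq_Qbq_Q=\sum_{\wh R=Q}\int b^R$, and the first claim follows by downward induction on the generation.
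\end{proof}

Let $Q^*=(4d+1)Q$ be the concentric half-open dilate of $Q$, so that $P\subseteq Q$ implies $P^*\subseteq Q^*$. Set $\zeta=\big(\bigvee_Qp_Q\chi_{Q^*}\big)^\perp$. Lemma \ref{cz}(i) and the identity $1-q_Q=\sum_{P\supseteq Q}p_P$ give
\begin{equation}\label{zeta}
\varphi(\zeta^\perp)\lesssim\frac{\|f\|_1}{\lambda},
\qquad\text{and}\qquad
\zeta(x)\le q_Q\quad\text{whenever }x\in Q^* .
\end{equation}

\begin{rk}\label{credit1}
This subsection is not new. The projections $q_Q$ are from \cite{Cuc}, the projection $\zeta$ is from \cite{P,C}, and $f=g+b$ is the decomposition of \cite{CCP} that is used in \cite{HLX}.
\end{rk}

\section{Proof of Theorem \ref{main}: an oscillation estimate}

To each cube $P$ we attach the nonnegative scalar weight
$$w_P(y)=\tau(p_Pf(y))+2^{d+1}\lambda\,\tau(p_P),\qquad y\in P .$$
By Lemma \ref{cz}(i),
\begin{equation}\label{mass}
\sum_P\int_Pw_P\lesssim\|f\|_1 .
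\end{equation}
For a scalar function $h$, its weighted oscillation on $P$ is
$$\omega_P(h)=\frac1{|P|}\int_P\int_P|h(y)-h(z)|\,w_P(y)\,dy\,dz .$$

\begin{prop}\label{key}
For every cube $Q$ and every integrable $h:Q\to\C$,
$$\Big\|\int_Qh\,b^Q\Big\|_{L_1(\M)}\le8\sum_{P\subseteq Q}\omega_P(h).$$
\end{prop}

The noncommutativity is dealt with in the following lemma. In this section $\|\cdot\|_p$ is the norm of $L_p(\M)$.

\begin{lem}\label{block}
Let $R\subseteq Q$, and let $A\subseteq R$ be measurable with $|A|\ge|R|/2$. Then
$$\Big\|\int_A(b^Q-b^R)\Big\|_1\le2\sum_{R\subsetneq P\subseteq Q}\int_Aw_P .$$
\end{lem}

\begin{proof}
Put $r=q_{\wh R}$ and $p=q_{\wh Q}-q_{\wh R}=\sum_{R\subsetneq P\subseteq Q}p_P$. With $u=\int_Af$ and $v=\int_Ag$,
$$\int_A(b^Q-b^R)=pup+pur+rup-pv(p+r)-rvp .$$
By \eqref{cuc}, $rur\le|R|\,rf_Rr\le2^{d+1}\lambda|A|$. So H\"older's inequality gives
$$\|pur\|_1+\|rup\|_1\le2\|p\|_2\|pu^{1/2}\|_2\|u^{1/2}r\|_\infty\le\tau(pu)+2^{d+1}\lambda|A|\tau(p).$$
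Also $\|pup\|_1=\tau(pu)$. By Lemma \ref{cz}(ii), each of the two terms containing $v$ has norm at most $2^d\lambda|A|\tau(p)$. The total is $2\tau(pu)+2^{d+2}\lambda|A|\tau(p)$, which is the stated bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We first show that for every measurable set $S$,
\begin{equation}\label{sets}
\Big\|\int_Sb^Q\Big\|_1\le4\sum_{P\subseteq Q}\omega_P(\chi_S).
\end{equation}
We use downward induction on the generation of $Q$. Beyond generation $L$ we have $b^Q=0$. Since $\int b^Q=0$, neither side of \eqref{sets} changes when $S$ is replaced by its complement, so we may assume that $|S\cap Q|\le|Q|/2$.

Let $\mathcal R$ be the family of maximal cubes $R\subseteq Q$ with $|S\cap R|>|R|/2$. These are disjoint proper subcubes of $Q$. By Lebesgue's differentiation theorem they cover $S\cap Q$ up to a null set. Therefore
$$\int_Sb^Q=\sum_{R\in\mathcal R}\int_Sb^R+\sum_{R\in\mathcal R}\int_{S\cap R}(b^Q-b^R).$$
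By the induction hypothesis, the first sum has norm at most $4\sum\omega_P(\chi_S)$, taken over the cubes $P$ contained in a member of $\mathcal R$. By Lemma \ref{block}, the second has norm at most $2\sum\int_{S\cap P}w_P$, taken over the cubes $P\subseteq Q$ that strictly contain a member of $\mathcal R$. For a cube of the latter kind, maximality gives $|P\setminus S|\ge|P|/2$, and so
$$\int_{S\cap P}w_P\le2\,\frac{|P\setminus S|}{|P|}\int_{S\cap P}w_P\le2\,\omega_P(\chi_S).$$
No cube is of both kinds, and \eqref{sets} follows.

Now let $h$ be real and put $S_t=\{y\in Q:h(y)>t\}$. On $Q$ we have $h=\int_\R(\chi_{S_t}-\chi_{(-\infty,0)}(t))\,dt$ and $|h(y)-h(z)|=\int_\R|\chi_{S_t}(y)-\chi_{S_t}(z)|\,dt$. As $\int b^Q=0$, Fubini's theorem yields
$$\int_Qh\,b^Q=\int_\R\Big(\int_{S_t}b^Q\Big)dt
\qquad\text{and}\qquad
\omega_P(h)=\int_\R\omega_P(\chi_{S_t})\,dt .$$
Integrating \eqref{sets} in $t$ proves the proposition for real $h$, with constant $4$. For complex $h$, take real and imaginary parts.
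\end{proof}

\begin{rk}\label{credit2}
Estimating an off-diagonal corner by factoring through a square root, as in Lemma \ref{block}, is Cadilhac's idea; see \cite{CCP,HLX}. The closest precedent for that lemma is \cite[Lemma 2.2]{HWWX2}, where consecutive generations of off-diagonal terms are added before the $L_1$-norm is taken. In \cite{HWWX1}, a convolution kernel is expanded in characteristic functions of dyadic cubes, with coefficients controlled by its oscillation. The new step here is to let each level set of $h$ choose its own blocks of generations. In the next section, the majorant by a sum of moduli follows \cite{HLX}. Setting aside the cubes that cross a sphere is classical \cite[Chapter II]{S}.
\end{rk}

\section{Proof of Theorem \ref{main}: the maximal estimate}

We shall find projections $e_1,e_2\in\N$ such that
\begin{align}
\sup_{\varepsilon>0}\|e_1(T_\varepsilon g)e_1\|_\infty&\lesssim\lambda,
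&\varphi(e_1^\perp)&\lesssim\|f\|_1/\lambda,\label{good}\\
\sup_{\varepsilon>0}\|e_2(T_\varepsilon b)e_2\|_\infty&\lesssim\lambda,
&\varphi(e_2^\perp)&\lesssim\|f\|_1/\lambda.\label{bad}
\end{align}
Then $e=e_1\wedge e_2$ gives \eqref{weak}, after $\lambda$ is replaced by a constant multiple of itself.

\subsection{Estimate for the good function: \eqref{good}}
By \eqref{strong} we can write $T_\varepsilon g=ay_\varepsilon c$ with $\|y_\varepsilon\|_\infty\le1$ and $\|a\|_{2p_0}^2,\|c\|_{2p_0}^2\lesssim\|g\|_{p_0}$. Let $e_1=\chi_{[0,\lambda]}(aa^*+c^*c)$. Then $\|e_1a\|_\infty$ and $\|ce_1\|_\infty$ are at most $\lambda^{1/2}$, so $\|e_1(T_\varepsilon g)e_1\|_\infty\le\lambda$. By Chebyshev's inequality and Lemma \ref{cz}(ii),
$$\varphi(e_1^\perp)\lesssim\lambda^{-p_0}\|g\|_{p_0}^{p_0}\lesssim\|f\|_1/\lambda .$$

\subsection{Estimate for the bad function: \eqref{bad}}
For $x\in\R^d$, let $\W(x)$ be the family of maximal cubes $Q$ with $x\notin Q^*$. These cubes partition $\R^d\setminus\{x\}$. If $Q\in\W(x)$, then $x\in(\wh Q)^*\setminus Q^*$. Hence, for $y\in Q$,
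\begin{equation}\label{whitney}
\ell(Q)\le|x-y|\lesssim\ell(Q)
\qquad\text{and}\qquad
\zeta(x)b(y)\zeta(x)=\zeta(x)b^Q(y)\zeta(x),
\end{equation}
where the identity comes from \eqref{zeta}. Define
$$Z_Q(x)=\int_Qk(x,y)b^Q(y)\,dy,\qquad
F(x)=\sum_{Q\in\W(x)}\big(|\re Z_Q(x)|+|\im Z_Q(x)|\big).$$
For each $x$, only finitely many terms of the sum are nonzero.

\begin{lem}\label{majorant}
We have $\|F\|_1\lesssim\|f\|_1$.
\end{lem}

\begin{proof}
A cube $P$ lies in at most one member of $\W(x)$, and if it does, then $x\notin P^*$. So Proposition \ref{key} gives
$$\|F(x)\|_{L_1(\M)}\le16\sum_{P:\,x\notin P^*}\omega_P(k(x,\cdot)).$$
If $y,z\in P$ and $x\notin P^*$, then $|x-y|\ge2d\,\ell(P)\ge2|y-z|$. Integrating in $x$ and using \eqref{hor} and \eqref{mass}, we obtain
\begin{align*}
\|F\|_1&\le16\sum_P\frac1{|P|}\int_P\int_P\Big(\int_{x\notin P^*}|k(x,y)-k(x,z)|\,dx\Big)w_P(y)\,dy\,dz\\
&\lesssim\sum_P\int_Pw_P\lesssim\|f\|_1 .\qedhere
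\end{align*}
\end{proof}

\begin{proof}[Proof of estimate \eqref{bad}]
Put $e_2=\zeta\wedge\chi_{[0,\lambda]}(F)$. By \eqref{zeta} and Lemma \ref{majorant}, $\varphi(e_2^\perp)\lesssim\|f\|_1/\lambda$.

Fix $\varepsilon>0$ and write $B=\{y:|x-y|\le\varepsilon\}$. By \eqref{whitney},
$$\zeta(x)T_\varepsilon b(x)\zeta(x)
=\zeta(x)\Big(\sum_{Q\in\W(x)}\int_{Q\setminus B}k(x,y)b^Q(y)\,dy\Big)\zeta(x).$$
Write the sum as $U_\varepsilon(x)+V_\varepsilon(x)$, where $U_\varepsilon$ collects the cubes disjoint from $B$, and $V_\varepsilon$ the cubes that meet both $B$ and its complement.

Since $U_\varepsilon(x)$ is a sum of some of the $Z_Q(x)$ with $Q\in\W(x)$, its real and imaginary parts lie between $-F(x)$ and $F(x)$. Hence $\|e_2U_\varepsilon e_2\|_\infty\le2\lambda$.

By \eqref{whitney}, the cubes in $V_\varepsilon(x)$ have side comparable to $\varepsilon$ and meet $B$. They are disjoint, so their number is bounded in terms of $d$. On each of them $|k(x,y)|\lesssim|Q|^{-1}$ by \eqref{size}, and $\pm b^Q\le q_{\wh Q}(f+g)q_{\wh Q}$. Separating the real and imaginary parts of $k$, we get from \eqref{cuc} and Lemma \ref{cz}(ii) that
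$$\Big\|\int_{Q\setminus B}k(x,y)b^Q(y)\,dy\Big\|_\infty
\lesssim\|q_{\wh Q}(f_Q+g_Q)q_{\wh Q}\|_\infty\le2^{d+1}\lambda .$$
Thus $\|V_\varepsilon\|_\infty\lesssim\lambda$. As $e_2\le\zeta$, this proves \eqref{bad}, and with it Theorem \ref{main}.
\end{proof}

\section{Proof of Theorem \ref{single}}

Write $T$ for $T\otimes id_\M$. By linearity and density, it suffices to show that $\varphi(\chi_{(3\lambda,\infty)}(|Tf|))\lesssim\|f\|_1/\lambda$ for the positive step function $f$ fixed above. The size condition played no role in Lemma \ref{majorant}, and by local integrability $Z_Q(x)$ is defined for almost every $x\notin Q^*$. So we may keep $F$ and $e_2$ from Section 4.

Let $R\in\Q_L$. The projection $\zeta$ takes a constant value $\zeta_R$ on $R$. If $P\in\Q_L$ and $P\subseteq R^*$, then $R\subseteq P^*$, so $\zeta_R\le q_P$ by \eqref{zeta}. Since $qbq=0$, the step function $\zeta_Rb\zeta_R$ vanishes on $R^*$. The kernel representation and \eqref{whitney} therefore give, for almost every $x\in R$,
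$$\zeta(x)Tb(x)\zeta(x)=T(\zeta_Rb\zeta_R)(x)=\zeta(x)\Big(\sum_{Q\in\W(x)}Z_Q(x)\Big)\zeta(x).$$
As for $U_\varepsilon$, it follows that $\|e_2(Tb)e_2\|_\infty\le2\lambda$.

Let $e=e_2\wedge\chi_{[0,\lambda]}(|Tg|)$. Then $\|e(Tf)e\|_\infty\le3\lambda$. Chebyshev's inequality, the $L_{p_0}$ bound and Lemma \ref{cz}(ii) give $\varphi(e^\perp)\lesssim\|f\|_1/\lambda$. Finally, the difference $Tf-e(Tf)e=e^\perp Tf+e(Tf)e^\perp$ has support of trace at most $2\varphi(e^\perp)$. Hence
$$\varphi\big(\chi_{(3\lambda,\infty)}(|Tf|)\big)\le2\varphi(e^\perp)\lesssim\|f\|_1/\lambda ,$$
which completes the proof. \qed

\end{document}
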